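# Deterministic Expander Decomposition with Almost Optimal Overhead in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We study expander decomposition in undirected graphs with unit capacities. Given a graph with $n$ vertices and $m$ edges and a parameter $\phi$, the goal is to partition the vertices into $\phi$-flow-expanders while cutting few edges. In general, $\Omega(\phi m\log n)$ edges must be cut. We give a deterministic algorithm that, for any fixed $\epsilon>0$ and every $\phi$, runs in time $O(m^{1+\epsilon})$ and cuts $O(\phi m\log n\log\log n)$ edges. Letting $\epsilon$ tend to zero, it cuts $\phi m\log^{1+o(1)}n$ edges in time $m^{1+o(1)}$.

Overhead $\log^{1+o(1)}n$ was previously achieved only by the linear-programming algorithm of Bansal, Jambulapati and Saranurak, whose bound $\log n\cdot\exp(O(\sqrt{\log\log n}))$ we also improve. We extend the result to fully dynamic graphs. The main tool is a ball-growing procedure, inspired by the eligible layers of Chuzhoy and Zhang, that pays for a cut with the entropy of the resulting partition.

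## 1 Introduction

We study the expander decomposition problem. The input is a simple undirected graph $G=(V,E)$ with $n$ vertices and $m$ unit-capacity edges, a weight $A(v)\ge0$ for each vertex, and a parameter $\phi$. In the standard case, $A(v)=\deg(v)$.

A *demand* $D$ assigns a non-negative value to each unordered pair of vertices. It is *$A$-restricted* if $\sum_uD(u,v)\le A(v)$ for all $v$. A set $S\subseteq V$ is a *$\phi$-flow-expander* if every $A$-restricted demand between its vertices can be routed in $G[S]$ with congestion $1/\phi$. This implies that $S$ is a *$\phi$-cut-expander*: every $X\subseteq S$ has at least $\phi\min\{A(X),A(S\setminus X)\}$ edges to $S\setminus X$.

An *expander decomposition* is a partition of $V$ into such sets, called *clusters*. Its *overhead* is the number of inter-cluster edges divided by $\phi A(V)$. These decompositions are a basic subroutine in algorithms for flows, cuts and dynamic graphs, which inherit both their overhead and their running time. One would therefore like the smallest possible overhead and a running time close to linear, preferably without randomization.

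**Lower bounds.** The hypercube requires overhead $\Omega(\log n)$, even for cut-expanders [AALG18, BJS26]. For cut-expanders, recursively removing sparse cuts matches this bound [KVV04], but it requires solving an NP-hard problem.

**Polynomial-time algorithms.** With approximate sparse cuts, the same recursion has overhead $O(\log^{1.5}n)$ for cut-expanders and $O(\log^2n)$ for flow-expanders. Bansal, Jambulapati and Saranurak [BJS26], building on [BKS24], recently obtained overhead $\log n\cdot\exp(O(\sqrt{\log\log n}))$ for flow-expanders. Theirs is the closest earlier result. It solves a multicommodity flow LP at every node of a recursion whose depth may be polynomial.

**Fast algorithms.** Saranurak and Wang [SW19] gave a randomized $\tilde O(m/\phi)$-time algorithm for cut-expanders with overhead $O(\log^3n)$. The overhead was reduced to $O(\log^2n)$ in [ADK23], and Vaughn [Vau26] gives faster algorithms with this overhead. Deterministic algorithms with running time $m^{1+\epsilon}$ have larger polylogarithmic overhead [CGL+20, Chu23].

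**Dynamic algorithms.** Expander pruning [SW19] handles a deletion by removing vertices of total degree $O(1/\phi)$, amortized. The fully dynamic decomposition of [GRST21] has recourse independent of $\phi$, but loses $n^{o(1)}$ factors. A decremental decomposition that only refines its clusters appears in [PSZZ26].

To our knowledge, no algorithm with running time $m^{1+\epsilon}$, even a randomized one, has had overhead $o(\log^{1.5}n)$ for cut-expanders or $o(\log^2n)$ for flow-expanders. This leaves a basic question: *can almost optimal overhead be achieved in almost-linear time?* We show that it can.

### 1.1 Our Results

Throughout, $1/\phi$ and the weights $A(v)$ are integers bounded by $\mathrm{poly}(n)$.

**Theorem 1.1.** *There is a deterministic algorithm that, given $G$, $A$, $\phi$ and $0<\epsilon\le1$, partitions $V$ into $\phi$-flow-expanders with at most*
$$2^{\mathrm{poly}(1/\epsilon)}\cdot\phi A(V)\cdot\log N\log\log N$$
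*inter-cluster edges, where $N\ge4$ bounds the number of vertices of positive weight. Its running time is $2^{\mathrm{poly}(1/\epsilon)}\,m^{1+\epsilon}\,n^{o(1)}+O(n)$.*

For fixed $\epsilon$, the overhead is $O(\log n\log\log n)$. Taking $\epsilon=(\log\log\log n)^{-c}$ for a small constant $c>0$ gives the following.

**Corollary 1.2.** *In a graph without isolated vertices, a flow-expander decomposition with overhead $\log n\cdot(\log\log n)^{1+o(1)}$ can be computed deterministically in time $m^{1+o(1)}$.*

We also maintain such a decomposition under updates. The *recourse* of an update is the number of edges that enter or leave the set of inter-cluster edges.

**Theorem 1.3.** *For every fixed $\epsilon>0$, there is a deterministic algorithm that maintains a partition of an initially empty graph, undergoing edge insertions and deletions, into $\phi$-flow-expanders with respect to the current degrees. The overhead and the amortized recourse are $O(\log n\log\log n)$. The amortized update time is $O(n^\epsilon/\phi^4)$.*

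Our overhead exceeds the lower bound by a factor of $O(\log\log n)$, and we do not close this gap. We also do not treat general edge capacities.

### 1.2 Our Techniques

We adapt two ideas from the dynamic shortest-paths algorithm of Chuzhoy and Zhang [CZ23].

**Routing or spreading.** The first idea is to certify a cluster by embedding a graph whose routing paths have constant length. This avoids the logarithmic loss of embedding an ordinary expander. We try to embed a generalized de Bruijn graph [II81] of degree $m^{O(\epsilon)}$, using multiplicative weights with a dynamic distance oracle [GK07, Mad10, HLS24].

If almost all of its edges are embedded, we treat the others as fake edges [CGL+20] and trim the cluster [SW19] with one minimum cut computation. Otherwise, we obtain edge lengths under which the vertex weight is spread out.

**Eligible scales.** The second idea is the rule by which [CZ23] split a cluster, a relative of Seymour's ball growing [Sey95]. A layer of a ball is eligible for cutting if its growth is small compared with the progress that the cut makes. A budget pays for the cut, and an eligible layer exists because there are only $O(\log\log n)$ scales of progress.

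In our setting, the cost of a ball depends on the length of its edges, while the progress depends on the weight of its vertices. These may lie in different parts of the graph. The algorithm of [BJS26] deals with this through nets, which increase radii by a constant factor at each scale. That is the source of its $\exp(\sqrt{\log\log n})$ term.

We instead apply the eligibility test to an entire partition. At each scale, we grow new parts around the centers of the previous ones. A center is handicapped by the logarithm of the inverse weight of its part. If the new partition has high entropy, the entropy pays for its cut. If not, the average distance to a center increases only by a small *additive* amount at the next scale. Since the weight is spread out, this cannot happen at every scale.

The growing step combines region growing [LR99, GVY96], shifted distances [MPX13] and cones [EEST08]. The trade-off between entropy and distance is familiar from vector quantization [CLG89].

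**Organization.** Section 2 contains preliminaries. Section 3 proves Theorem 1.1 from two lemmas, which are proved in Sections 4 and 5. Section 6 proves Theorem 1.3.

## 2 Preliminaries

### 2.1 Notation

For a function $f$ and a set $X$, we write $f(X)=\sum_{x\in X}f(x)$. The set of edges of a graph $H$ with exactly one endpoint in $X$ is $\delta_H(X)$. Given edge lengths $\ell$, we write $\mathrm{dist}_\ell$ for the shortest-path distance, and $\bar d_\ell=\min\{1,\mathrm{dist}_\ell\}$. Arithmetic operations, including logarithms, have unit cost.

For weights $a$ on a set $S$ with $a(S)=k>0$, the *entropy* of a partition $\mathcal P$ of $S$ is
$$\mathrm{Ent}(\mathcal P)=\sum_{P\in\mathcal P}\frac{a(P)}k\ln\frac k{a(P)}.$$
Parts of weight zero contribute zero. If at most $N$ vertices have positive weight, then $\mathrm{Ent}(\mathcal P)\le\ln N$.

### 2.2 Linked Graphs

Let $H=(S,E)$ be a graph with non-negative vertex weights $a$. For a finite-valued pseudometric $d$ on $S$, let
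$$d(E)=\sum_{uv\in E}d(u,v),\qquad \mathrm{med}_a(d)=\min_{z\in S}\sum_{v\in S}a(v)d(v,z).$$

**Definition 2.1.** The pair $(H,a)$ is *$q$-linked* if $\mathrm{med}_a(d)\le q\,d(E)$ for every $d$. Given $\sigma:S\to\mathbb R_{\ge0}$, it is *$(q,\sigma)$-linked* if, for every $d$ and every $z\in S$,
$$\mathrm{med}_a(d)\le q\,d(E)+\sum_{v\in S}\sigma(v)d(v,z).$$

**Observation 2.2.** *If $(H,a)$ is $q$-linked, then every $a$-restricted demand can be routed in $H$ with congestion $q$.*

*Proof.* By LP duality, $D$ can be routed with congestion $q$ if and only if $\sum D(u,v)d(u,v)\le q\,d(E)$ for all pseudometrics $d$. By the triangle inequality, the left side is at most $\sum_va(v)d(v,z)$ for every $z$. ∎

The next lemma removes the error term $\sigma$ when a single-commodity cut condition holds.

**Lemma 2.3.** *Let $(H,a)$ be $(q,\sigma_0)$-linked, and let $H'=(S',E')$ be a subgraph of $H$ with $S'\neq\emptyset$. For $v\in S'$, let $\sigma(v)$ be at least $\sigma_0(v)$ plus $q$ times the number of edges of $E\setminus E'$ incident to $v$. Suppose that*
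$$2\sigma(X)\le a(X)+4q|\delta_{H'}(X)|\qquad\text{for all }X\subseteq S'.\tag{1}$$
*Then $(H',a+\sigma)$ is $11q$-linked.*

*Proof.* Fix a pseudometric $d$ on $S'$. Let $z\in S'$ minimize $\sum_{v\in S'}a(v)d(v,z)$, and let $\mu$ be the minimum. Put $f(v)=d(v,z)$ and $s=\sum_{v\in S'}\sigma(v)f(v)$.

Extend $d$ to $S$ by placing every vertex of $S\setminus S'$ at $z$. The extension has $\mathrm{med}_a$ equal to $\mu$. Each edge of $E\setminus E'$ has length at most the sum of $f$ over its endpoints in $S'$. Definition 2.1 therefore gives $\mu\le q\,d(E')+s$.

Next, apply (1) to the sets $\{v:f(v)>t\}$ and integrate over $t\ge0$. Since $|f(u)-f(v)|\le d(u,v)$, we get $2s\le\mu+4q\,d(E')$.

The two inequalities give $s\le5q\,d(E')$ and $\mu\le6q\,d(E')$. Thus $\mu+s\le11q\,d(E')$. ∎

### 2.3 Distance Oracles and Minimum Cuts

We use two published results.

**Theorem 2.4** ([HLS24], Theorem 1.1 and the path-reporting guarantee following it). *There is a constant $c>0$ such that the following holds for $1/\log^cn\le\delta\le1$. Consider an $n$-vertex undirected graph with polynomially bounded positive integral edge lengths and $m$ initial edges, undergoing edge insertions and deletions. There is a deterministic $2^{\mathrm{poly}(1/\delta)}$-approximate distance oracle with initialization time $O(m^{1+\delta})$, update time $O(n^\delta)$ and query time $O(\log\log n/\delta^4)$. It can also report an approximate shortest simple path $P$ in additional time $O(|P|n^\delta)$.*

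We use the oracle as follows. Given two vertices and a threshold $\Delta$, it either certifies that their distance exceeds $\Delta$, or returns a simple path of length at most $\alpha\Delta$ between them. Here $\alpha=2^{\mathrm{poly}(1/\delta)}$ is the square of its approximation factor. If $\delta<1/\log^cn$, then $n\le2^{\mathrm{poly}(1/\delta)}$ and we use Dijkstra's algorithm instead.

**Theorem 2.5** ([BCK+23]). *A maximum $s$-$t$ flow and a minimum $s$-$t$ cut in a graph with $m$ edges and integral capacities at most $U$ can be computed deterministically in time $m^{1+o(1)}\log(2U)$.*

## 3 The Decomposition Algorithm – Proof of Theorem 1.1

Theorem 1.1 follows from the next statement.

**Theorem 3.1.** *There is an integer $Q=2^{\mathrm{poly}(1/\epsilon)}$ for which the following holds. Let $G$ have at most $n$ vertices and $m$ edges. Let its vertex weights $a$ be multiples of $1/K$, where $K$ and the weights are at most $\mathrm{poly}(n)$, and at most $N$ weights are positive, with $N\ge4$. A deterministic algorithm partitions $V$ into clusters $S$ such that each $(G[S],a)$ is $Q$-linked and at most $\Gamma a(V)$ edges are cut, where*
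$$\Gamma=\mathrm{poly}(1/\epsilon)\log N\log\log N.$$
*The running time is $2^{\mathrm{poly}(1/\epsilon)}m^{1+\epsilon}n^{o(1)}+O(|V|)$.*

Indeed, apply it with $a=Q\phi A$. By Observation 2.2, every $A$-restricted demand in a cluster can be routed with congestion $Q/(Q\phi)=1/\phi$.

We fix the parameters
$$p=\lceil4/\epsilon\rceil,\qquad\gamma=\frac1{64p},\qquad J=2\left\lceil\log_2\frac{4\ln N}\gamma\right\rceil.$$
We say that positive edge lengths $\ell$ on $H=(S,E)$ are *spreading* for weights $a$ of total $k$ if
$$\ell(E)\le k\qquad\text{and}\qquad\mathrm{med}_a(\bar d_\ell)\ge\gamma k.$$

**Lemma 3.2.** *There is an integer $q=2^{\mathrm{poly}(1/\epsilon)}$ and a deterministic algorithm with the following guarantee. Given a connected $m$-edge graph $H=(S,E)$ and weights $a$ of total $k\in[1,m]$, it returns, in time $2^{\mathrm{poly}(1/\epsilon)}m^{1+\epsilon}$, one of the following:*

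- *spreading lengths $\ell$; or*
- *a function $\sigma$ with $\sigma(S)\le k/4$ such that $(H,a)$ is $(q,\sigma)$-linked.*

**Lemma 3.3.** *Let $H=(S,E)$ be a connected $m$-edge graph with weights $a$ of total $k>0$, at most $N$ of them positive. Given spreading lengths, a deterministic algorithm finds, in time $O(Jm\log(2m))$, a partition $\mathcal P$ of $S$ such that:*

- *$\mathrm{Ent}(\mathcal P)\ge\gamma/(4J)$; and*
- *at most $(128J/\gamma^2)\cdot k\cdot\mathrm{Ent}(\mathcal P)$ edges join different parts.*

We first derive Theorem 3.1, with $Q=11q$. The lemmas are proved in the next two sections.

### 3.1 Description of the Algorithm

To process a vertex set, we split it into connected components and handle each component $S$ separately. We start with $V$. Write $H=G[S]$ and $k=a(S)$, and use the first of the following cases that applies.

**Case 1: $|S|=1$ or $k\le1$.** Output $S$. Since $H$ is connected, $d(v,z)\le d(E(H))$ for all $v,z$. So $(H,a)$ is $1$-linked.

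**Case 2: $k>|E(H)|$.** Output every vertex of $S$ as a singleton. This cuts at most $k$ edges.

If neither case applies, we run the algorithm of Lemma 3.2.

**Case 3: it returns spreading lengths.** Compute the partition of Lemma 3.3 and process each part recursively.

**Case 4: it returns $\sigma$.** Find a set $P\subseteq S$ that maximizes
$$2\sigma(P)-a(P)-4q|\delta_H(P)|.$$
This is a minimum cut problem, with source capacities $2\sigma(v)$, sink capacities $a(v)$ and edge capacities $4q$. The values of $\sigma$ constructed in Section 4 have a polynomially bounded common denominator, so Theorem 2.5 applies. Output $S'=S\setminus P$, and process $P$ recursively.

To justify Case 4, first compare $P$ with the empty set. This gives
$$a(P)+4q|\delta_H(P)|\le2\sigma(S)\le k/2.$$
Hence $a(P)\le k/2$ and $|\delta_H(P)|\le k/8\le a(S')$.

Next, compare $P$ with $P\cup X$ for $X\subseteq S'$. Writing $H'=H[S']$, we get
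$$2\sigma(X)+4q|E(X,P)|\le a(X)+4q|\delta_{H'}(X)|.$$
So (1) holds for the function $\sigma(v)+q|E(\{v\},P)|$. By Lemma 2.3, $(H',a)$ is $Q$-linked.

### 3.2 Bounding the Number of Cut Edges

The edges cut in Cases 2 and 4 are charged to the weight of vertices that are output in the same step. Their total number is at most $a(V)$.

For Case 3, give each set $S$ of the current partition of $V$ the budget $a(S)\ln a(S)$. Splitting $S$ into a partition $\mathcal P$ lowers the total budget by exactly $a(S)\mathrm{Ent}(\mathcal P)\ge0$. The total decrease over the algorithm is $a(V)$ times the entropy of the final partition, which is at most $a(V)\ln N$.

By Lemma 3.3, Case 3 therefore cuts at most $(128J/\gamma^2)a(V)\ln N$ edges. Since $J=O(\log\log N+\log(2/\epsilon))$, the bound on $\Gamma$ follows.

### 3.3 Bounding the Running Time

Suppose that the heaviest part in Case 3 has weight $(1-\xi)k$. Then
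$$\frac\gamma{4J}\le\mathrm{Ent}(\mathcal P)\le\xi+\xi\ln(N/\xi)\le(2+\ln N)\sqrt\xi.$$
So $\xi\ge1/\mathrm{poly}(\log N/\epsilon)$. In Case 4, the weight is at least halved.

Recursive calls are made only from sets of weight between $1$ and $m$. The recursion depth is thus $\mathrm{poly}(\log n/\epsilon)$. The subgraphs at each depth are disjoint, so Lemmas 3.2 and 3.3 and Theorem 2.5 give the claimed time. This proves Theorem 3.1. ∎

## 4 Routing or Spreading – Proof of Lemma 3.2

### 4.1 Tokens and Requests

We first replace the weights by $\kappa=\max\{2,\lceil k\rceil\}$ equal *tokens*. Each has weight $k/\kappa\in[1/2,1]$.

Take a closed walk that traverses each edge of a spanning tree twice. List the vertices in order of first visit, and give them consecutive half-open intervals of $[0,k)$ of lengths $a(v)$. Token $x\in\{0,\dots,\kappa-1\}$ corresponds to the interval $[xk/\kappa,(x+1)k/\kappa)$. We place it at the vertex whose interval contains $xk/\kappa$, and identify it with that vertex when measuring distances.

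Every vertex whose interval meets that of token $x$ lies on the segment of the walk from token $x$ to token $x+1$. For the last token, this segment runs to the end of the walk. These segments do not overlap, and each token has weight at most $1$. So, for every pseudometric $d$ and every vertex $z$,
$$\Big|\sum_va(v)d(v,z)-\frac k\kappa\sum_xd(x,z)\Big|\le2d(E).\tag{2}$$

Let $t=\lceil\kappa^{1/p}\rceil$. The set $\mathcal R$ of *requests* consists of the $\kappa t$ pairs
$$(x,\ (tx+i)\bmod\kappa),\qquad0\le x<\kappa,\quad0\le i<t,$$
counted with multiplicity. Each token is the first entry of $t$ requests and the second entry of $t$ requests. Let $b=k/(\kappa t)$, so that $1/(2t)\le b\le1/t$.

**Claim 4.1.** *For every pseudometric $d$,*
$$\mathrm{med}_a(d)\le2d(E)+2pb\sum_{(x,y)\in\mathcal R}d(x,y).$$

*Proof.* Start at a uniformly random token $x_0$ and follow $p$ random outgoing requests. Each step is uniformly distributed in $\mathcal R$. The walk ends at $x_p=(t^px_0+I)\bmod\kappa$, where $I$ is uniform in $\{0,\dots,t^p-1\}$.

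Since $t^p\ge\kappa$, each value of $x_p$ has probability at least $1/(2\kappa)$ given $x_0$. Thus, for independent uniform tokens $x,y$,
$$\mathbb E\,d(x,y)\le2\,\mathbb E\,d(x_0,x_p)\le\frac{2p}{\kappa t}\sum_{(x',y')\in\mathcal R}d(x',y').$$
Now apply (2) with $z=y$, and average over $y$. ∎

### 4.2 Routing the Requests

Let $\alpha$ be the factor from Section 2.3 for $\delta=1/p$. Set
$$R=\lceil\log_2(2m)\rceil,\qquad\Delta=\frac{10m}{\gamma k},\qquad Z=\left\lceil\frac{\kappa t\alpha\Delta}m\right\rceil=\left\lceil\frac{10\alpha}{\gamma b}\right\rceil.$$
For each edge $e$, a counter $n_e$, initially zero, records the number of chosen paths that contain $e$.

The algorithm runs rounds $i=0,\dots,R-1$. In round $i$, we initialize the distance oracle and keep it updated with the lengths
$$\ell_i(e)=2^{\max\{0,\lceil n_e/Z\rceil-i\}}.$$
We submit each request to the oracle with threshold $\Delta$. If a path is returned, we choose it and increment its counters. Otherwise, the request is *skipped* in this round. If a round skips more than $4\gamma\kappa t$ requests, we stop at the end of that round.

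**Claim 4.2.** *Throughout round $i$, we have $\ell_i(E)\le5m$ and $n_e\le2RZ$ for all $e$.*

*Proof.* Let $y(e)=2^{n_e/Z}$. Then
$$y(e)/2^i\le\ell_i(e)\le1+2y(e)/2^i.$$
A path chosen in round $i$ is simple and has $y$-length at most $2^i\alpha\Delta$. Since $2^{1/Z}\le1+1/Z$, choosing it increases $y(E)$ by at most $2^i\alpha\Delta/Z\le2^im/(\kappa t)$.

Round $i$ therefore increases $y(E)$ by at most $2^im$. Initially $y(E)=m$, so $y(E)\le2^{i+1}m$ throughout round $i$. This gives $\ell_i(E)\le5m$ and $n_e\le Z(R+\log_2m)\le2RZ$. ∎

**Case 1: some round $i$ skips more than $4\gamma\kappa t$ requests.** Let $\ell=\ell_i/\Delta$ at the end of this round. Then $\ell(E)\le\gamma k/2$.

Lengths only increase within a round, so every request skipped in it has $\bar d_\ell$-distance $1$. Each token appears $2t$ times among the requests. By the triangle inequality, the average $\bar d_\ell$-distance of a token from any vertex $z$ exceeds $2\gamma$. By (2),
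$$\mathrm{med}_a(\bar d_\ell)\ge2\gamma k-2\ell(E)\ge\gamma k.$$
Hence $\ell$ is spreading, and we return it.

**Case 2: every round skips at most $4\gamma\kappa t$ requests.** Let $s_v$ count the endpoints of skipped requests located at $v$, over all rounds. Define $\sigma(v)=2pb\,s_v/R$. Then
$$\sigma(S)\le2pb\cdot8\gamma\kappa t=16p\gamma k=k/4.$$

Fix a pseudometric $d$ and a vertex $z$. In each round, bound the distance of a routed request by the $d$-length of its path. Bound that of a skipped request $(x,y)$ by $d(x,z)+d(y,z)$. Averaging over the rounds and using Claim 4.2, we obtain
$$\sum_{(x,y)\in\mathcal R}d(x,y)\le2Z\,d(E)+\frac1R\sum_vs_v\,d(v,z).$$
We have $Zb\le11\alpha/\gamma$. By Claim 4.1, $(H,a)$ is $(q,\sigma)$-linked for $q=\lceil2+44p\alpha/\gamma\rceil$, and we return $\sigma$.

**Running time.** Each round makes $\kappa t$ queries and $O(m\log(2m))$ length changes. The reported paths have $\sum_en_e\le2RZm$ edges in total. Since $\kappa\le2m$, $t=O(m^{1/p})$ and $Z=O(\alpha t/\gamma)$, the total time is
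$$2^{\mathrm{poly}(1/\epsilon)}m^{1+2/p}\log^2(2m)\le2^{\mathrm{poly}(1/\epsilon)}m^{1+\epsilon}.$$
This proves Lemma 3.2. ∎

## 5 Finding an Eligible Scale – Proof of Lemma 3.3

In this section, $\mathrm{dist}=\mathrm{dist}_\ell$, $\bar d=\bar d_\ell$ and $\Lambda=\ell(E)\le k$. The following lemma handles a single scale.

**Lemma 5.1.** *Let $C\subseteq S$ be a non-empty set of centers, let $\pi$ be a positive probability distribution on $C$, and let $\beta>0$. In time $O(m\log(2m))$, a deterministic algorithm computes a map $c:S\to C$ such that:*

- *at most $4\beta\Lambda$ edges $uv$ have $c(u)\ne c(v)$; and*
- *for every $v\in S$ and every $z\in C$,*
$$\mathrm{dist}(v,c(v))\le\mathrm{dist}(v,z)+\frac{1+\ln(1/\pi(z))}\beta.$$

We complete the proof of Lemma 3.3 first, and then prove Lemma 5.1.

### 5.1 Passing Through the Scales

A map $c:S\to S$ partitions $S$ into its fibers. We denote the entropy of this partition by $\mathrm{Ent}(c)$. The *distortion* of $c$ is
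$$D(c)=\frac1k\sum_va(v)\,\bar d(v,c(v)).$$
Let
$$\tau=\frac{\gamma^2}{32J},\qquad\beta_j=\frac8\gamma\,2^j.$$

We start with the identity map and process the scales $j=J-1,\dots,0$. At scale $j$, let $c$ be the current map. Put $\pi(z)=a(c^{-1}(z))/k$, and let $C$ be the support of $\pi$. Apply Lemma 5.1 with $\beta=\beta_j$ to obtain a map $c'$.

Scale $j$ is *eligible* if $\mathrm{Ent}(c')\ge\tau\beta_j$. If it is eligible, we return the partition defined by $c'$. Otherwise, we replace $c$ by $c'$ and continue.

A returned partition has entropy at least $\tau\beta_0=\gamma/(4J)$. The number of edges that it cuts is at most
$$4\beta_j\Lambda\le\frac{4k\,\mathrm{Ent}(c')}\tau=\frac{128J}{\gamma^2}\,k\,\mathrm{Ent}(c').$$
The running time is also as claimed. It remains to show that the algorithm returns.

**Claim 5.2.** *Some scale is eligible.*

*Proof.* Suppose that none is. We first check that
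$$\mathrm{Ent}(c)\le2\tau\beta_j\quad\text{at the start of scale }j.\tag{3}$$
For $j<J-1$, this holds because scale $j+1$ was not eligible. For $j=J-1$, the choice of $J$ gives $2^J/J\ge2^{J/2}\ge4\ln N/\gamma$. Thus
$$2\tau\beta_{J-1}=\frac{\gamma2^J}{4J}\ge\ln N\ge\mathrm{Ent}(c).$$

For each vertex $v$ of positive weight, $c(v)$ belongs to $C$. Use the second guarantee of Lemma 5.1 with $z=c(v)$. The inequality remains true when both distances are truncated at $1$. Averaging it with weights $a(v)/k$ and applying (3), we get
$$D(c')\le D(c)+\frac{1+\mathrm{Ent}(c)}{\beta_j}\le D(c)+2\tau+\frac1{\beta_j}.$$
The identity has distortion zero. Hence the final map $c^*$ satisfies
$$D(c^*)\le2J\tau+\frac2{\beta_0}=\frac{\gamma^2}{16}+\frac\gamma4.$$

Scale $0$ was not eligible, so $\mathrm{Ent}(c^*)<\gamma/(4J)\le\gamma/8$. The heaviest fiber of $c^*$ contains at least a fraction $e^{-\mathrm{Ent}(c^*)}\ge1-\gamma/8$ of the weight. Let $z$ be its center. Since $\bar d\le1$,
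$$\frac1k\sum_va(v)\,\bar d(v,z)\le D(c^*)+\frac\gamma8<\gamma.$$
This contradicts the assumption that $\ell$ is spreading. ∎

### 5.2 Growing the Parts – Proof of Lemma 5.1

Give each center the offset $o(z)=\ln(1/\pi(z))/\beta$, and let
$$\psi(v)=\min_{z\in C}\{\mathrm{dist}(v,z)+o(z)\}.$$
Place each vertex $v$ in the *cell* $U_z$ of one minimizing center $z$. One run of Dijkstra's algorithm computes $\psi$ and the cells.

The *reduced cost* of traversing an edge $e$ from $u$ to $v$ is $\ell(e)+\psi(u)-\psi(v)$. It lies in $[0,2\ell(e)]$.

We process the centers in any order. Let $H'$ be the subgraph induced by the vertices that are still unassigned when center $z$ is processed. If $U_z$ has no vertex in $H'$, we skip $z$.

Otherwise, let $r(v)$ be the least reduced cost of a path in $H'$ from $U_z\cap V(H')$ to $v$, and let $X_\rho=\{v:r(v)\le\rho\}$. Define
$$\nu(\rho)=2\Lambda\pi(z)+2\sum_{e\in E(H'):\ e\cap X_\rho\ne\emptyset}\ell(e).$$
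We find the least $\rho\ge0$ such that
$$|\delta_{H'}(X_\rho)|\le\beta\,\nu(\rho).\tag{4}$$
We then set $c(v)=z$ for all $v\in X_\rho$, and remove $X_\rho$ from $H'$. Every vertex is assigned no later than the step in which its own cell is processed.

**Claim 5.3.** *Condition (4) holds for some $\rho\le\rho^*$, where $\rho^*=\ln(1+1/\pi(z))/\beta$.*

*Proof.* Write each edge of $H'$ as $e=uv$ with $r(u)\le r(v)$. Define
$$F(\rho)=2\Lambda\pi(z)+\sum_{e=uv}\min\big\{2\ell(e),\ \max\{0,\rho-r(u)\}\big\}.$$
This function is continuous and piecewise linear. It satisfies $F(0)=2\Lambda\pi(z)$ and $F(\rho)\le\nu(\rho)\le2\Lambda(1+\pi(z))$.

An edge leaving $X_\rho$ has $r(u)\le\rho<r(v)\le r(u)+2\ell(e)$. So the right derivative of $F$ at $\rho$ is at least $|\delta_{H'}(X_\rho)|$.

If (4) failed throughout $[0,\rho^*]$, we would have $F'>\beta F$ there. Then
$$F(\rho^*)>2\Lambda\pi(z)e^{\beta\rho^*}=2\Lambda(1+\pi(z)),$$
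which is impossible. ∎

**Cut edges.** Each edge contributes to the chosen value of $\nu$ for at most one center, because it is then removed. These values therefore sum to at most $4\Lambda$. By (4), at most $4\beta\Lambda$ edges are cut.

**Distances.** Suppose that $c(v)=z$. Some path from a vertex $u\in U_z$ to $v$ has reduced cost at most $\rho^*$. Reduced costs telescope along the path, so $\mathrm{dist}(u,v)\le\rho^*+\psi(v)-\psi(u)$. Also, $\mathrm{dist}(z,u)=\psi(u)-o(z)$. Hence
$$\mathrm{dist}(z,v)\le\psi(v)+\rho^*-o(z)=\psi(v)+\frac{\ln(1+\pi(z))}\beta\le\psi(v)+\frac1\beta.$$
The second guarantee now follows from the definition of $\psi$.

**Running time.** We grow $X_\rho$ with Dijkstra's algorithm, and test (4) at each distinct value of $r$. The search scans only edges incident to the set that is then removed. The total time is $O(m\log(2m))$. This proves Lemma 5.1, and hence Lemma 3.3. ∎

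## 6 The Fully Dynamic Algorithm – Proof of Theorem 1.3

We use the following version of expander pruning [SW19]. Its proof uses local load balancing, in the spirit of [AL93].

**Lemma 6.1.** *Let $q,K\ge1$ be integers, and let $(H,a)$ be $q$-linked, where $H=(S,E)$. Suppose that each $a(v)$ is a positive multiple of $1/K$ with $a(v)\ge\deg_H(v)/K$. Let $M=Ka(S)$.*

*A deterministic data structure supports two operations: deleting an edge and marking a vertex. In response, it removes vertex sets $P_1,P_2,\dots$ from the graph. Let $H'$ be the remaining graph. Let $\sigma(v)$ be $q$ times the sum of the number of marks on $v$ and the number of edges of $H$ at $v$ that are missing from $H'$. After $r$ operations:*

- *$(H',a+\sigma)$ is $11q$-linked, unless $H'$ is empty; and*
- *$\sum_i\big(a(P_i)+\sigma(P_i)+|\delta_{H'}(P_i)|\big)\le40qr$, where each term is evaluated when $P_i$ is removed.*

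*The total time is $O(M+(r+1)q^4K^4\log^2(2M))$.*

### 6.1 Maintaining the Decomposition

We derive Theorem 1.3 from Lemma 6.1. Let $Q$ and $\Gamma$ be as in Theorem 3.1, with $N=\max\{n,4\}$. If $\phi>1/(22Q)$, the partition into singletons suffices. Otherwise, let $K=\lfloor1/(11Q\phi)\rfloor$, so that $K\ge2$ and $1/K\le22Q\phi$.

We divide time into phases. A phase that starts with $m_0$ edges lasts for $T=\max\{1,\lceil m_0/K\rceil\}$ updates. The next phase starts immediately after its last update. Let $w(v)$ be the degree of $v$ at the start of the phase, plus the number of edges inserted at $v$ since then. We use the weights $w/K$.

At the start of a phase, we apply Theorem 3.1 to the non-isolated vertices. Isolated vertices are singleton clusters. Whenever a cluster with at least two vertices is created, we start a data structure from Lemma 6.1 for it. The structure uses $q=Q$ and the current induced subgraph and weights. Updates are handled as follows.

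- A deleted edge is deleted from the structure that contains it, if there is one.
- For an insertion, we take the two endpoints in turn, increment $w$, and mark the endpoint in its structure, if it has one. We then add the edge to $G$, but not to any existing structure.
- When a struct removes a set $P$, we split $P$ into new clusters by applying Theorem 3.1 to $G[P]$ with the current weights.

**Expansion.** In each structure, the current weights $w/K$ are at most $a+\sigma$, and $H'$ is a subgraph of $G$. So every cluster is $11Q$-linked for $w/K$. Since $w\ge\deg_G$, Observation 2.2 routes every degree-restricted demand in the cluster with congestion $11QK\le1/\phi$.

**Overhead and recourse.** The phase starts with at most $2\Gamma m_0/K$ inter-cluster edges. Its first $r$ updates cause at most $2r$ operations.

By Lemma 6.1, the removed sets have total weight $O(Qr)$, and their boundaries within the structures contain $O(Qr)$ edges. Decomposing these sets cuts $O(Q\Gamma r)$ more edges. The inserted edges contribute at most $r$. Clusters only split during a phase, so no edge becomes an inter-cluster edge twice.

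Between updates we have $r\le m_0/K\le m_0/2$, so the current number $m$ of edges is at least $m_0/2$. The number of inter-cluster edges is thus
$$O(Q\Gamma m_0/K)=O(Q^2\Gamma\phi m).$$
The recourse of the phase, including the rebuild that ends it, is $O(Q\Gamma T)$.

**Update time.** Each call to Theorem 3.1 involves at most $K$ edges per unit of weight. The calls made during the phase, including the final rebuild, have total weight $O(QT)$. For fixed $\epsilon$, they take time $Kn^{2\epsilon+o(1)}$ per update. The structures take amortized time $O(K^4\log^2n)$ per update. Rescaling $\epsilon$ proves Theorem 1.3. ∎

### 6.2 Pruning – Proof of Lemma 6.1

Let $h=192qK\lceil\log_2(2M)\rceil$ and $\zeta=1/(Kh)$. We maintain a flow $g$ on $H'$, initially zero. Its values are multiples of $\zeta$, and at most $4q$ units cross any edge. When an edge leaves $H'$, its flow is discarded.

The *mass* $x(v)$ of a vertex is $2\sigma(v)$ minus its net outflow. Its *height* is $h\,x(v)/a(v)$. Each vertex also has an integral *label*, initially zero. Whenever the label and the height differ by at least $1$, the label is reset to the integer nearest to the height.

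After an operation, we apply the following rules until neither applies, giving priority to the first.

1. If an edge $uv$ carries less than $4q$ units from $u$ to $v$, and the label of $u$ exceeds that of $v$ by at least $4$, *push* $\zeta$ units from $u$ to $v$.
2. If some label is at least $h$, remove the set $P$ of Claim 6.2 below.

When neither rule applies, $x(v)\le a(v)$ for all $v$. For every set $X$, the quantity $2\sigma(X)$ equals $x(X)$ plus the net outflow of $X$, so (1) holds. Lemma 2.3 with $\sigma_0=0$ gives the first assertion.

Let $L_i$ be the set of remaining vertices with label at least $i$.

**Claim 6.2.** *When the second rule is applied, there is an index $i\in(h/2,h]$ such that $P=L_i$ satisfies*
$$2\sigma(P)\ge a(P)/4+4q|\delta_{H'}(P)|.$$

*Proof.* Let $\xi=1/(32qK)$. We have $a(L_h)\ge1/K$ and $(1+\xi)^{h/6}\ge2M$. So some $i\in\{h,h-3,\dots,h/2+3\}$ satisfies $a(L_{i-3})\le(1+\xi)a(L_i)$. Take $P=L_i$.

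No push is possible, so every edge from $P$ to the complement of $L_{i-3}$ carries $4q$ units out of $P$. At most $K\xi\,a(P)=a(P)/(32q)$ other edges leave $P$. The net outflow of $P$ is therefore at least $4q|\delta_{H'}(P)|-a(P)/4$.

All heights in $P$ exceed $h/2$, so $x(P)\ge a(P)/2$. Adding the two bounds proves the claim. ∎

**Size of the removed sets.** Removing $P$ raises $\sigma$ on the surviving vertices by $q|\delta_{H'}(P)|\le\sigma(P)/2$. The total of $\sigma$ over $H'$ thus falls by at least $\sigma(P)/2$. Each operation raises this total by at most $2q$, so $\sum_i\sigma(P_i)\le4qr$.

Claim 6.2 also gives $a(P)\le8\sigma(P)$ and $|\delta_{H'}(P)|\le\sigma(P)/(2q)$. The second assertion follows.

**Running time.** An *event* is a mark at a surviving vertex, or the loss of an edge at a surviving vertex. There are at most $2r+\sum_i|\delta_{H'}(P_i)|\le4r$ events. Each changes one mass by at most $6q$.

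We first bound the masses during events. At all times, $x(v)\ge-4qKa(v)$. Just before an operation or a removal, every surviving vertex has $x(v)\le a(v)$. It then undergoes at most $Ka(v)$ events before pushing resumes. Hence $|x(v)|\le7qKa(v)$ during events.

Consider the potential $\Phi=\sum_vx(v)^2/a(v)$, which is initially zero. An event increases $\Phi$ by $O(q^2K)$, and removing vertices cannot increase it. A push goes between vertices whose heights differ by more than $2$. It changes $\Phi$ by at most
$$-4\zeta/h+2K\zeta^2=-2\zeta/h.$$
The number of pushes is therefore
$$O(rq^2Kh/\zeta)=O(rq^4K^4\log^2(2M)).$$

We keep a list of the edges on which a push is possible. We re-examine an edge after a push on it, and re-examine all edges at $v$ when the label of $v$ changes. Between two such changes, $x(v)$ changes by at least $a(v)/(2h)\ge\zeta\max\{1,\deg_H(v)\}/2$. So this work costs $O(1)$ per push and $O(q/\zeta)$ per event.

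Finally, we keep the vertices in buckets by label, together with the weight of each bucket. All labels of at least $h$ share one bucket. Finding and removing $P$ then takes time $O(h+Ka(P))$. Since $a(P)\ge1/K$, there are $O(qKr)$ removals. These costs are within the stated bound. ∎
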